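\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Instantons on surfaces with cylindrical ends\\ and parabolic bundles}
\author{Claude}
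\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X=S-D$ be a K\"ahler surface with cylindrical ends, where $S$ is compact and $D$ is a smooth curve. We prove that finite energy $U(r)$--instantons on $X$ correspond to polystable parabolic bundles on $S$ whose graded bundles along $D$ are semistable. There is no restriction on the rank, the degree or the flat limits. The underlying existence theorem for Hermitian--Einstein metrics is proved in all dimensions.
\end{abstract}

\section{Introduction}

Let $S$ be a compact K\"ahler surface and let $D\subset S$ be a smooth curve, each of whose components has self-intersection zero. The complement $X=S-D$ carries complete K\"ahler metrics whose ends are asymptotic to cylinders on flat circle bundles over the components of $D$. Fix such a metric, an integer $r\ge2$, and a Hermitian holomorphic line bundle $\cD$ on $S$.

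Write $\cM$ for the moduli space of all finite energy $U(r)$--instantons on $X$ with determinant $\cD$. The limiting holonomy of an instanton around a component of $D$ has eigenvalues $e^{2\pi i\alpha_j}$ with $\alpha_j\in[0,1)$, and the $\alpha_j$ are called its weights. Write $\cZ$ for the set of isomorphism classes of polystable rank $r$ parabolic bundles on $(S,D)$ with parabolic determinant $\cD$. Stability here has two parts. The graded bundle along $D$ must be semistable, and the parabolic slope inequality must hold for those subsheaves which have the same slope along $D$ as the whole bundle.

\begin{maintheorem}\label{main}
There is a natural bijection $\Psi\colon\cM\to\cZ$. It preserves weights, and it takes the irreducible instantons onto the stable bundles. If $\Psi([A])=[\cE]$ then the energy of $A$ is
\begin{equation}\label{energy}
e(A)=8\pi^2\Bigl(c_2(\cE)-\frac{r-1}{2r}\,c_1(\cE)^2\Bigr).
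\end{equation}
For each choice of weights $\alpha$ and energy $e$, the restriction $\Psi\colon\cM_{\alpha,e}\to\cZ_{\alpha,e}$ is a homeomorphism.
\end{maintheorem}

(Precise definitions are in Section \ref{defs}. The last assertion includes the reducible instantons.) The existence part of Theorem \ref{main} comes from the following result.

\begin{maintheorem}\label{HE}
Let $S$ be a compact K\"ahler manifold of any dimension $n\ge2$, let $D$ be a smooth divisor whose normal bundle has zero real first Chern class, and give $S-D$ a cylindrical K\"ahler metric. A parabolic bundle on $(S,D)$ admits an adapted Hermitian--Einstein metric if and only if it is polystable. The determinant may be any prescribed standard metric, and the Chern connection is then unique.
\end{maintheorem}

Owens \cite{owens}, proving a conjecture of Donaldson \cite{d95}, established the correspondence for $S=\Sigma\times\CP^1$ in rank two and odd degree. In that case every flat limit is irreducible, and the bundles are stable along $D$. Guo \cite{guo} had treated cylinders on circle bundles of nonzero degree, a geometry which we do not consider. Existence theorems on asymptotically cylindrical manifolds were proved by S\'a Earp \cite{saearp} and Jacob--Walpuski \cite{jw} for bundles which are stable along $D$; the latter also allow reflexive sheaves, which we do not. Zhang \cite{zhang} obtained an algebraic criterion, on certain complete manifolds including cylindrical surfaces, for bundles which are polystable along $D$. Our slope condition is a parabolic form of his stability with respect to a pair of classes. On $\R\times S^1\times T^2$, Charbonneau--Hurtubise \cite{ch} treated generic flat limits. Yoshino \cite{yoshino} constructed the map $\Psi$ there for arbitrary limits and left the converse open. The full correspondence on $\R\times T^3$, which Mochizuki \cite[Remark 3.11]{mochizuki} expected, is a special case of Theorem \ref{main}.

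The main new case is that of a graded bundle which is semistable but not polystable. Such a bundle has no Hermitian--Einstein metric on $D$, so there is no translation-invariant model for the end. The metric we seek degenerates as we approach $D$, although more slowly than any exponential.

The proof has four steps. We first construct a model for the end. It is a path of metrics on the graded bundle which satisfies Newton's equation for the Donaldson functional; when $D$ is a curve this is a monopole on $D\times\R_+$. Using only a lower bound for the functional, we show that the velocity of the path tends to zero. Secondly we define $\Psi$, by extending the holomorphic bundle of an instanton across $D$. Thirdly we prove that $\Psi$ is bijective. Injectivity is a Liouville theorem. For surjectivity we show that algebraic stability implies analytic stability of the model, and apply a theorem of Mochizuki. Lastly we prove continuity in both directions, using the fact that our estimates for the model are uniform in families.

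\section{Definitions and notation}\label{defs}

Let $S$ be a compact connected K\"ahler manifold of dimension $n\ge2$. Let $D=\bigsqcup D_\lambda$ be a nonempty smooth divisor whose normal bundle has zero real first Chern class, so that $[D_\lambda][D_{\lambda'}]=0$ for all $\lambda,\lambda'$. Put $X=S-D$. Whenever instantons are mentioned, $n=2$. We omit the index $\lambda$ when working on one end.

Choose a metric on $\cO(D_\lambda)$ which is flat on $D_\lambda$, and let $e^{-t_\lambda}$ be the norm of the canonical section. We arrange that the functions $t_\lambda$ are nonnegative with disjoint supports, and we set $t=\sum t_\lambda$, $X_T=\{t\le T\}$ and $Y_T=\{t=T\}$.

Near each point of $D$ there are holomorphic coordinates $(w,z)$, with $w$ in a ball $B$, such that $D=\{z=0\}$ and $t+\log|z|$ is smooth and vanishes on $D$. We call these \emph{charts}, use finitely many of them, and shrink them when necessary. Write $z=e^{-\tau-i\theta}$. Components and derivatives of tensors in a chart are taken with respect to $(w,\tau,\theta)$. A quantity is \emph{negligible} if, for some $\delta>0$, it and all its derivatives are $O(e^{-\delta t})$. It is \emph{slow} if it and all its derivatives are $O(e^{\epsilon t})$ for every $\epsilon>0$. A smooth function on $S$ which vanishes on $D$ is negligible, and so is the product of a slow and a negligible quantity.

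\begin{definition}
A K\"ahler form $\omega$ on $X$ is \emph{cylindrical} if $\omega=\omega_S+i\partial\dbar\varphi$, where $\omega_S$ is a smooth closed real $(1,1)$--form on $S$ with positive restriction $\omega_D$ to $D$, and $\varphi-a_\lambda t^2$ is negligible near $D_\lambda$ for some constants $a_\lambda>0$.
\end{definition}

In a chart, $\omega-(\omega_D+a\,d\tau\wedge d\theta)$ is then negligible. Examples are given by any K\"ahler form $\omega_S$ and $\varphi=\epsilon t^2$ with $\epsilon$ small. The product metric on $\Sigma\times S^1\times\R$ is another example. We fix $\omega$.

Let $\Delta=i\Lambda\partial\dbar$. For a Hermitian holomorphic bundle let $K=i\Lambda F$. A superscript $0$ denotes the trace-free part. A holomorphic section $s$ satisfies
\begin{equation}\label{bochner}
\Delta|s|^2=|\nabla s|^2-\langle Ks,s\rangle,\qquad \Delta\log|s|^2\ge-|K|.
\end{equation}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_T=\chi(t/T)$. Then $|d\chi_T|=O(T^{-1})$ and $|\partial\dbar\chi_T|=O(T^{-2})$.

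A \emph{parabolic bundle} is a holomorphic bundle $\cE$ of rank $r$ on $S$, with a decreasing flag of holomorphic subbundles $\cE^\alpha\subset\cE|_{D_\lambda}$ on each component, indexed by finitely many weights $\alpha\in[0,1)$. Its graded bundle on $D_\lambda$ is $V=\bigoplus V_\alpha$. A local holomorphic frame $e_1,\dots,e_r$ with weights $\alpha_1,\dots,\alpha_r$ is \emph{adapted} if $\cE^\alpha$ is spanned by the $e_j$ with $\alpha_j\ge\alpha$. We also write $\alpha$ for the diagonal matrix of weights. Let $\delta_0$ be the least nonzero value of $|\alpha_j-\alpha_l-m|$ with $m\in\Z$. The removable singularity theorem gives the following.

\begin{lemma}\label{growth}
Let $g$ be a matrix function in a chart, holomorphic in $z$ for $z\ne0$, with $g_{jl}=O(e^{(\alpha_j-\alpha_l+\eta)\tau})$ for some $\eta<\delta_0$. Then $g$ extends holomorphically over $z=0$ and preserves the flag there.
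\end{lemma}

If a metric $h$ on $\cE|_X$ has matrix $H$ in an adapted frame, put $\hat H=e^{\alpha\tau}He^{\alpha\tau}$. We call $h$ \emph{adapted} if $\hat H^{\pm1}=O(e^{\epsilon t})$ for every $\epsilon>0$ in every chart. An adapted metric determines the parabolic bundle. Indeed the sections of $\cE$ with values in $\cE^\alpha$ along $D$ are the holomorphic sections off $D$ whose norm is $O(e^{(\epsilon-\alpha)t})$ for all $\epsilon>0$.

Let $\cF\subset\cE$ be a saturated subsheaf of rank $p$. At a general point of $D_\lambda$ the flag induces $p$ weights on $\cF$; let $m_\lambda(\cF)$ be their sum. Set
\[
\hat c_1(\cF)=c_1(\cF)+\sum_\lambda m_\lambda(\cF)[D_\lambda],\quad
\mu(\cF)=\frac{\hat c_1(\cF)[\omega_S]^{n-1}}p,\quad
\mu_\lambda(\cF)=\frac{c_1(\cF)[D_\lambda][\omega_S]^{n-2}}p .
\]

\begin{definition}\label{stable}
The parabolic bundle $\cE$ is \emph{stable} if
\begin{itemize}
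\item[(i)] on each $D_\lambda$ the graded bundle $V$ is $\omega_D$--semistable, that is, every $V_\alpha$ is semistable of slope $\mu_\lambda(\cE)$;
\item[(ii)] $\mu(\cF)<\mu(\cE)$ for every saturated $\cF$ of rank $0<p<r$ such that $\mu_\lambda(\cF)=\mu_\lambda(\cE)$ for all $\lambda$.
\end{itemize}
It is \emph{polystable} if it is a direct sum of stable bundles with the same $\mu$ and the same $\mu_\lambda$.
\end{definition}

Condition (i) implies that $\cE|_{D_\lambda}$ is semistable. A saturated subsheaf is a subbundle at a general point of $D_\lambda$, so under (i) we have $\mu_\lambda(\cF)\le\mu_\lambda(\cE)$ for every $\cF$.

A metric on $\det\cE|_X$ is \emph{standard} if it is $\exp(-2\sum m_\lambda(\cE)t_\lambda)$ times a smooth metric on $\det\cE$. Its curvature form $iF$ extends to a smooth form $\gamma_\cE$ on $S$, which represents $2\pi\hat c_1(\cE)$. By a \emph{Hermitian--Einstein metric} we mean an adapted metric $h$ with standard determinant and $K^0(h)=0$.

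Now let $n=2$. Let $E\to X$ be a Hermitian bundle of rank $r$ with $\det E=\cD|_X$. It is unique up to isomorphism, since $X$ has the homotopy type of a $3$--complex.

\begin{definition}
An \emph{instanton} is a unitary connection $A$ on $E$ which induces the Chern connection of $\cD$, such that $F_A^0$ is anti-self-dual and $e(A)=\int_X|F^0_A|^2=\int_X\tr(F_A^0\wedge F_A^0)$ is finite.
\end{definition}

An instanton defines a holomorphic structure on $E$, with $K^0=0$. The space $\cM$ is the quotient of the set of instantons by the gauge transformations of determinant one. It has the quotient of the $C^\infty$ topology on compact sets.

The set $\cZ$ consists of the classes of polystable $\cE$ for which the $m_\lambda(\cE)$ are integers and $\det\cE\cong\cD(-\sum m_\lambda(\cE)D_\lambda)$. The metric of $\cD$ is then a standard metric on $\det\cE$. Let $\cZ_{\alpha,e}$ be the subset with given weights and multiplicities on each $D_\lambda$, and with the right side of (\ref{energy}) equal to $e$. It has the quotient of the $C^\infty$ topology on $\dbar$--operators. Thus $[\cE_\nu]\to[\cE]$ when, for large $\nu$, there are smooth flag-preserving isomorphisms under which the $\dbar$--operators converge. Both $\cM$ and $\cZ_{\alpha,e}$ are first countable, being quotients of metrisable spaces by group actions.

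\section{Estimates on cylindrical ends}

We start with the maximum principle and two of its consequences.

\begin{lemma}\label{max}
\begin{itemize}
\item[(a)] For small $\delta>0$ there are constants $T_0,C_0$ with the following property. If $u$ is upper semicontinuous on $X$, $u\le o(t)$ and $\Delta u\ge-be^{-\delta t}$ with $b\ge0$, then $\sup_Xu\le\sup_{X_{T_0}}u+C_0b$. If $b=0$ then $u$ is constant.
\item[(b)] A holomorphic section $s$ of a bundle with $K=0$ on $X$ is parallel if $\log|s|\le o(t)$.
\item[(c)] If $g$ is negligible and $\int_Xg=0$, then $\Delta u=g$ has a bounded solution.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Delta t$ is negligible, for small $\delta$ and for $t\ge T_0$ we have $\Delta e^{-\delta t}\ge C_0^{-1}e^{-\delta t}$ and $\Delta(t-e^{-\delta t})\le0$. The function $u+C_0be^{-\delta t}-\epsilon(t-e^{-\delta t})$ is subharmonic there and tends to $-\infty$. Letting $\epsilon\to0$ gives the estimate in (a). If $b=0$ the supremum is attained, so $u$ is constant.

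In (b), it follows from (a) and (\ref{bochner}) that $|s|$ is constant, and then that $\nabla s=0$.

For (c), the inequalities of Hardy and Poincar\'e give $\int(1+t)^{-2}u^2\le C\int|du|^2$ when $u$ has mean zero on $X_{T_0}$. The Riesz representation theorem therefore gives a solution with $du\in L^2$. Interior estimates show that it is $O(\sqrt t)$, and (a) shows that it is bounded.
\end{proof}

We also need an interior estimate of the kind proved by Bando and Siu \cite{bs}, with polynomial dependence on the $C^0$ bound.

\begin{lemma}\label{interior}
Let $H$ be the matrix of a metric with $K^0=0$, in a holomorphic frame over a coordinate ball. Suppose that $\det H=1$ and $|H^{\pm1}|\le R$. Then $\|H\|_{C^j}\le C_jR^{C_j}$ on a smaller ball. The constants depend only on the balls and on bounds for the K\"ahler metric.
\end{lemma}

\begin{proof}
Here $K=0$. Regard $\Upsilon=H^{-1}\partial H$ as a section of $T^{*1,0}\otimes\operatorname{End}$. Then $\dbar\Upsilon=F$, and the Bianchi identity gives $\dbar^*\dbar\Upsilon=0$. The only curvature term in the Weitzenb\"ock formula comes from $T^{*1,0}$, so $\Delta|\Upsilon|_H^2\ge-C|\Upsilon|_H^2$. We also have
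\[
\Delta\tr H=g^{j\bar l}\tr(\Upsilon_l^\dagger H\Upsilon_j)\ge R^{-1}|\Upsilon|_H^2 .
\]
Integrating this against a cut-off function bounds $\int|\Upsilon|_H^2$ by $CR^2$. The mean value inequality then bounds $\sup|\Upsilon|_H^2$ by $CR^2$. Finally $\Delta H$ is a quadratic expression in $dH$ with coefficients linear in $H^{-1}$, so the $L^p$ and Schauder estimates give the result.
\end{proof}

Applying the lemma in the local frames $z^{-\alpha_j}e_j$, after rescaling the determinant, shows that $\hat H^{\pm1}$ is slow for every Hermitian--Einstein metric.

We next recall results of R\aa de \cite[Theorems 1, 2 and Proposition 7.2]{rade}. On a closed manifold of dimension two or three, with any compact structure group, the Yang--Mills flow exists for all time and converges. Moreover, in an $L^2_1$ neighbourhood of a flat connection,
\[
\|d_\Gamma^*F_\Gamma\|_{L^2}\ge c\,\|F_\Gamma\|_{L^2}^{2-\kappa}
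\]
for some $c>0$ and $\kappa\in(0,1)$. By Uhlenbeck compactness this holds with uniform constants for all connections $\Gamma$ on a given bundle with $\|F_\Gamma\|_{L^2}\le\epsilon_0$. Let $\Gamma_u$ be the flow starting at such a connection, and put $y=\|F_{\Gamma_u}\|^2$. Then $\dot y=-2\|\dot\Gamma_u\|^2$ and $\|\dot\Gamma_u\|\ge cy^{1-\kappa/2}$. So the limit is flat, and changing the variable of integration to $y$ gives
\begin{equation}\label{rade}
\int_0^\infty\|F_{\Gamma_u}\|^2\,du\le C\|F_\Gamma\|^{2\kappa},\qquad
\int_0^\infty\|F_{\Gamma_u}\|\,\|\dot\Gamma_u\|\,du\le C\|F_\Gamma\|^{1+\kappa}.
\end{equation}

The following is the finite length argument of Morgan, Mrowka and Ruberman \cite{mmr}. We include it because our metric is only asymptotically cylindrical, and because we need uniform constants.

\begin{proposition}\label{decay}
There are constants $\epsilon_1,\beta,C_j>0$ such that if $T_1$ is large and $A$ is an instanton with $\int_{t\ge T_1}|F_A^0|^2\le\epsilon_1$, then
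\[
\int_T^\infty\sup_{Y_t}|\nabla_A^jF_A^0|\,dt\le C_j(T-T_1)^{-\beta}\qquad(T\ge T_1+3).
\]
\end{proposition}

\begin{proof}
Identify an end with a product $Y\times[T_1,\infty)$, where $t$ is the second coordinate. Let $J(T)$ be the energy beyond $Y_T$, and let $\Gamma_T$ be the $PU(r)$--connection induced on $Y_T$. Uhlenbeck's small energy estimate \cite{dk} gives
\begin{equation}\label{small}
\sup_{Y_T}|\nabla_A^jF_A^0|\le C_j\bigl(J(T-1)-J(T+1)\bigr)^{1/2}\qquad(T\ge T_1+1).
\end{equation}

The values of the Chern--Simons functional at flat connections form finitely many cosets of a discrete subgroup of $\R$. This is because the space of flat connections modulo gauge has finitely many components, each connected by piecewise smooth paths. By (\ref{rade}), $\cs(\Gamma_T)$ lies within $C\|F_{\Gamma_T}\|^{1+\kappa}$ of this discrete set. With a suitable normalisation, $J(T)$ is the distance from $\cs(\Gamma_T)$ to its limit as $T\to\infty$, and the limit belongs to the set. For small $\epsilon_1$ it is the nearest point of the set. Hence
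\[
J\le C\|F_{\Gamma_T}\|^{1+\kappa}\le C(-J')^{(1+\kappa)/2}.
\]
It follows that $J(T)\le C(T-T_1-1)^{-(1+\kappa)/(1-\kappa)}$. The exponent is greater than one in absolute value. The result now follows from (\ref{small}) and the Cauchy--Schwarz inequality on dyadic intervals.
\end{proof}

\section{Semistable bundles on $D$}

In this section $D$ is connected and $V$ is a semistable bundle on $D$ with a metric $k_D$. All metrics on $V$ are taken to have the same determinant as $k_D$. Let $K_D=i\Lambda_{\omega_D}F$.

A path of metrics $k(\tau)$ defines a metric on the pullback of $V$ to a cylinder with K\"ahler form $\omega_D+a\,d\tau\wedge d\theta$. This metric has $K^0=0$ exactly when
\begin{equation}\label{newton}
\dot\Phi=2aK_D^0(k),\qquad\text{where }\Phi=k^{-1}\dot k .
\end{equation}

We normalise the Donaldson functional $M$ so that $\frac d{d\tau}M(k)=2a\int_D\tr(\Phi K^0_D(k))$ along any path. It is convex along the paths $u\mapsto ke^{us}$. Since $V$ is semistable, $M$ is bounded below, and there are metrics with $\sup|K_D^0|$ arbitrarily small. This is due to Donaldson \cite{d85} for curves and to Jacob \cite[Theorem 2]{jacob} in general.

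\begin{proposition}\label{model}
There is a solution $k(\tau)$ of (\ref{newton}) on $(0,\infty)$ such that $\sup_D|\Phi(\tau)|\to0$ as $\tau\to\infty$. Its matrix and the inverse matrix are slow. Moreover
\[
\int_1^\infty\|\nabla\Phi\|^2_{L^2(D)}\,d\tau<\infty,\qquad\int_D\tr(\Phi\dot\Phi)\to0 .
\]
A holomorphic splitting of $V$ which is orthogonal for $k_D$ is orthogonal for every $k(\tau)$.
\end{proposition}

\begin{proof}
On a compact K\"ahler manifold with nonempty boundary, the equation $K^0=0$ has a unique solution with prescribed determinant and boundary values \cite{d92}. Solve it on $D\times S^1\times[0,2\ell]$ with the value $k_D$ at both ends. By uniqueness the solution is independent of $\theta$, is symmetric about $\tau=\ell$, and respects any orthogonal holomorphic splitting. In particular $\Phi(\ell)=0$. We look for estimates which are independent of $\ell$.

Differentiating $K^0=0$ in $\tau$ gives $\nabla^*\nabla\Phi=0$ on the cylinder, so
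\begin{equation}\label{subh}
\Delta|\Phi|^2=|\nabla\Phi|^2 .
\end{equation}
Put $v(\tau)=\|\Phi(\tau)\|_{L^2(D)}$. Then $v^2$ is convex, and so $v$ is nonincreasing on $[0,\ell]$. Equation (\ref{newton}) also gives the conservation law
\begin{equation}\label{conserve}
\tfrac12v(\tau)^2=M(k(\tau))-M(k(\ell)).
\end{equation}
Thus $v\le v_0$, where $v_0^2=1+2(M(k_D)-\inf M)$.

Given $\epsilon>0$, choose $k_\epsilon$ with $M(k_\epsilon)\le\inf M+\epsilon$, and write $k(\tau)=k_\epsilon e^{s(\tau)}$. Put $\rho=(1+\|s\|^2_{L^2(D)})^{1/2}$. Then $\rho\rho'=\int_D\tr(s\Phi)$, so $|\rho'|\le v$, and
\[
\rho\rho''+\rho'^2=\int_D\tr(\dot s\Phi)+\int_D\tr(s\dot\Phi).
\]
In a unitary eigenframe of $s$, let $x_{jl}$ be the differences of the eigenvalues. Then
\[
\tr(\dot s\Phi)=\sum|\dot s_{jl}|^2\,\frac{\sinh x_{jl}}{x_{jl}}\ \ge\ \sum|\dot s_{jl}|^2\,\frac{4\sinh^2(x_{jl}/2)}{x_{jl}^2}=\tr\Phi^2 .
\]
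By (\ref{newton}), $\int_D\tr(s\dot\Phi)$ is the derivative of $M(k_\epsilon e^{us})$ at $u=1$. By convexity it is at least $M(k(\tau))-M(k_\epsilon)$, and by (\ref{conserve}) this is at least $\frac12v^2-\epsilon$. Therefore
\[
\rho\rho''\ge\tfrac12v^2-\epsilon\qquad\text{on }[0,\ell].
\]

Suppose that $v(T)^2\ge4\epsilon$ for some $T\le\ell$. Then $\rho''\ge\epsilon/(\rho(0)+v_0\tau)$ on $[0,T]$. Since $|\rho'|\le v_0$, integration gives
\begin{equation}\label{key}
\epsilon\log\bigl(1+v_0T/\rho(0)\bigr)\le2v_0^2 .
\end{equation}
This bounds $T$ independently of $\ell$, so $v(\tau)\to0$ uniformly in $\ell$. By (\ref{subh}) and the mean value inequality, $\sup_D|\Phi(\tau)|\le Cv(\tau-1)$ for $1\le\tau\le\ell-1$.

We also have $\|\log(k_D^{-1}k(\tau))\|_{L^2(D)}\le v_0\tau$. By (\ref{bochner}), $\Delta\log\tr(k_D^{-1}k)$ is bounded below. Hence $k^{\pm1}$ is bounded on compact subsets of $D\times(0,\infty)$, uniformly in $\ell$. By Lemma \ref{interior}, a subsequence of the solutions converges as $\ell\to\infty$.

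The limit has $\sup_D|\Phi|\to0$. So $\log(k_D^{-1}k)=o(\tau)$, and $k^{\pm1}$ is slow by Lemma \ref{interior}. Finally $v^2$ is convex and decreases to zero, and $(v^2)''=2a\|\nabla\Phi\|^2_{L^2(D)}$ by (\ref{subh}). This gives the two displayed assertions.
\end{proof}

\begin{lemma}\label{uniform}
Suppose that $D$ is a curve, and that $V_\nu$ and $V$ are semistable holomorphic structures on one smooth bundle, with $V_\nu\to V$. Then the paths $k_\nu$ constructed above from a fixed $k_D$ are slow, together with their inverses, uniformly in $\nu$.
\end{lemma}

\begin{proof}
We first claim that, for any holomorphic structure and any metric $k$ with $\|K_D^0(k)\|_{L^2}$ small,
\begin{equation}\label{gap}
M(k)-\inf M\le C\|K_D^0(k)\|_{L^2}^{2\kappa},
\end{equation}
with constants independent of the holomorphic structure. Let $k_u$ be the downward gradient flow of $M$ starting at $k$, which is gauge equivalent to the Yang--Mills flow \cite{d85}. Put $y(u)=\|K_D^0(k_u)\|^2$. By (\ref{rade}), the total decrease of $M$ along the flow is bounded by the right side of (\ref{gap}).

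Since $y$ is decreasing and integrable, $y=o(1/u)$. For any fixed $k'$ we have $\|\log(k_u^{-1}k')\|\le C+C\int_0^u\sqrt y=O(\sqrt u)$. By convexity,
\[
M(k_u)-M(k')\le C\sqrt{y(u)}\,\|\log(k_u^{-1}k')\|\to0 .
\]
So $M(k_u)\to\inf M$, which proves (\ref{gap}).

Now choose $k_\epsilon$ so that $K_D^0(k_\epsilon)$ is very small for $V$. It is then small for $V_\nu$ when $\nu$ is large. By (\ref{gap}), the one metric $k_\epsilon$ is within $\epsilon$ of minimising the functionals of all these $V_\nu$. Taking $\epsilon=1$ bounds $v_0$ uniformly in $\nu$. So (\ref{key}) is uniform in $\nu$, as are the estimates which follow it.
\end{proof}

\section{Parabolic bundles on $S$}\label{parabolic}

Let $\cE$ be a parabolic bundle satisfying condition (i) of Definition \ref{stable}, and fix a standard metric on $\det\cE$. We begin by transplanting the model of the last section to $\cE$.

Choose a smooth retraction $\varpi$ of a neighbourhood of $D$ onto $D$. Choose a smooth isomorphism $\cE\cong\varpi^*V$ there, which along $D$ is a splitting of the flag. Take $k_D$ so that the $V_\alpha$ are orthogonal and $\det k_D$ agrees with the smooth factor of the standard metric. For large $t$ give $\cE$ the metric $e^{-2\alpha t}\varpi^*k(t)$, with $k(\cdot)$ as in Proposition \ref{model}. Extend this metric over $X$, and rescale it by a function so that its determinant is the chosen one. We call the result the \emph{model metric} and denote it by $k$.

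Let $g$ be the matrix relating an adapted frame to the pullback of the induced frame of $V$. It is smooth, and along $D$ it preserves the flag and induces the identity on $V$. So $e^{-\alpha t}ge^{\alpha\tau}-1$ is negligible. Since $k(\cdot)$ is slow, the model metric satisfies
\begin{equation}\label{modelchart}
\hat H=k(w,\tau)+\text{negligible}.
\end{equation}
The matrix $e^{-2\alpha\tau}k(w,\tau)$ solves $K^0=0$ exactly for the form $\omega_D+a\,d\tau\wedge d\theta$. Hence $k$ is adapted, and
\begin{equation}\label{almost}
|K^0(k)|_k\le Ce^{-\delta t}.
\end{equation}

We now relate the slopes of subsheaves to curvature. For every smooth closed $(1,1)$--form $\gamma$ on $S$,
\begin{equation}\label{classes}
\int_X\chi_T\,\gamma\wedge\omega^{n-1}=[\gamma][\omega_S]^{n-1}+T\sum_\lambda c_\lambda[\gamma][D_\lambda][\omega_S]^{n-2}+o(1),
\end{equation}
where the constants $c_\lambda$ are positive. To see this, write $\omega^{n-1}-\omega_S^{n-1}=i\partial\dbar\varphi\wedge\Omega$ with $\Omega=\sum_j\omega^j\wedge\omega_S^{n-2-j}$, and move $i\partial\dbar$ onto $\chi_T$. Up to negligible terms the resulting integrand is
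\[
\tfrac12(n-1)\,a\,t^2\chi_T''\,d\tau\wedge d\theta\wedge\gamma\wedge\omega_D^{n-2},
\]
and $\int t^2\chi_T''\,dt=2T\int_0^\infty\chi$.

\begin{proposition}\label{degree}
Let $h$ be an adapted metric with standard determinant. Let $\cF\subset\cE$ be saturated of rank $p$, and let $\Pi$ be the orthogonal projection onto $\cF$. Then, as $T\to\infty$,
\[
\frac1{2\pi np}\int_X\chi_T\bigl(\tr(\Pi K^0(h))-|\dbar\Pi|^2\bigr)\omega^n
=\mu(\cF)-\mu(\cE)+T\sum_\lambda c_\lambda\bigl(\mu_\lambda(\cF)-\mu_\lambda(\cE)\bigr)+o(1).
\]
\end{proposition}

\begin{proof}
Give $\det\cF$ a smooth metric multiplied by $\exp(-2\sum m_\lambda(\cF)t_\lambda)$. Its curvature form $\gamma_\cF$ is smooth on $S$ and represents $2\pi\hat c_1(\cF)$. Let $\iota\colon\det\cF\to\ext^p\cE$ be the natural map, and put $u=\log|\iota|^2$. The Chern--Weil formula gives
\[
\tr(\Pi K^0(h))-|\dbar\Pi|^2=\Lambda\bigl(\gamma_\cF-\tfrac pr\gamma_\cE\bigr)-\Delta u .
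\]
This holds in the sense of distributions on $X$, because $\iota$ vanishes only in codimension two. By (\ref{classes}) it remains to prove that $\int u\,\Delta\chi_T\to0$.

In an adapted frame write $\iota=\sum f_Ie_I$, and let $\alpha_I$ be the sum of the weights in $I$. Then
\[
u=\log\sum_I|f_I|^2|z|^{2\alpha_I-2m(\cF)}+o(t),\qquad\min_I(\operatorname{ord}_Df_I+\alpha_I)=m(\cF).
\]
The second identity is seen at a general point of $D$, where part of an adapted frame spans $\cF$. So $\log|f|^2-o(t)\le u\le o(t)$, for a holomorphic function $f$ which is not identically zero on $D$. By subharmonicity, the mean of $\log|f|$ over $B\times\{|z|=e^{-\tau}\}$ is bounded below. Hence $\int_{T\le t\le2T}|u|=o(T^2)$, which suffices.
\end{proof}

The next result plays the part of \cite[Lemma 10.6]{simpson}. We do not know in general that the curvature of $k$ is integrable on discs transverse to $D$, so we use holonomy instead.

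\begin{proposition}\label{subsheaf}
Let $\cF\subset\cE|_X$ be a saturated subsheaf whose projection satisfies $\int_X|\dbar\Pi|^2<\infty$ for the model metric. Then $\cF$ extends to a saturated subsheaf of $\cE$ on $S$.
\end{proposition}

\begin{proof}
Work in a chart. For almost every $w$, the punctured disc over $w$ misses the singularities of $\cE/\cF$, and $\int|\nabla\Pi|^2\,d\tau\,d\theta$ is finite on it. Fix such a disc.

For the metric $e^{-2\alpha\tau}k(w,\tau)$, the connection form on the disc is $i(\frac12\Phi-\alpha)\,d\theta$ in a unitary frame which is parallel in the $\tau$ direction. By (\ref{modelchart}) and Proposition \ref{model}, the connection of $k$ is therefore $\nabla^0+o(1)$ in a suitable unitary frame, where $\nabla^0=d-i\alpha\,d\theta$ is flat.

Let $s$ be a nowhere zero holomorphic section of $L=\det\cF\subset\ext^p\cE$ over the punctured disc, and put $\hat s=s/|s|_k$. Then
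\[
\frac d{d\tau}\int\log|s|_k\,d\theta=\int\operatorname{Im}\langle\nabla_\theta\hat s,\hat s\rangle\,d\theta=G(\tau)+o(1),
\quad\text{where }G=\int\operatorname{Im}\langle\nabla^0_\theta\hat s,\hat s\rangle\,d\theta .
\]
The integral of $|\nabla^0\Pi|^2$ over $[\tau,\tau+1]\times S^1$ tends to zero. This has two consequences. First, the curvature which $\nabla^0$ induces on $L$ is $O(|\nabla^0\Pi|^2)$, so the oscillation of $G$ on $[\tau,\tau+1]$ tends to zero. Secondly, this interval contains a circle along which $L$ is almost parallel. The holonomy $e^{-iG}$ of $L$ around that circle is close to an eigenvalue of the holonomy of $\nabla^0$ on $\ext^p\cE$. So the distance from $G(\tau)$ to a fixed discrete subset of $\R$ tends to zero. As $G$ is continuous, it is bounded.

It follows that the mean of $\log|s|_k$ over circles is $O(\tau)$. The same is then true of the Euclidean norm of $s$ in an adapted frame. The latter mean is a convex function of $\tau$, whose second derivative measures the area of the map $[s]$ to projective space. This area is therefore finite, and $[s]$ extends over the puncture.

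Thus the ratios of the Pl\"ucker coordinates of $\cF$ are meromorphic off $D$, and extend meromorphically on almost every disc. By the theorem of Levi and Rothstein \cite[Chapter 1]{siu}, such functions extend meromorphically across $D$. The resulting meromorphic section of the Grassmann bundle of $\cE$ defines the extension of $\cF$.
\end{proof}

\section{From instantons to stable bundles}

Three propositions are needed to define $\Psi$ and to establish (\ref{energy}). The first extends the holomorphic bundle of an instanton. As in \cite{bj,ch}, we begin by solving the Cauchy--Riemann equation along transverse discs, but we use no rate of convergence.

\begin{proposition}\label{extension}
Let $A$ be an instanton. Then $(E,\dbar_A)$ has a unique extension to a parabolic bundle $\cE$ for which the metric of $E$ is adapted. The weights of $\cE$ are those of $A$, the $m_\lambda(\cE)$ are integers, and $\det\cE=\cD(-\sum m_\lambda(\cE)D_\lambda)$.
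\end{proposition}

\begin{proof}
Uniqueness was noted in Section \ref{defs}. In a chart, take a gauge with $A_\tau=0$, so that $\partial_\tau A=\iota_{\partial_\tau}F_A$. The trace of the right side is negligible. By Proposition \ref{decay}, $A$ converges with all derivatives to a connection on $B\times S^1$ whose curvature is scalar and pulled back from $B$.

After a gauge change independent of $\tau$, the limit is a scalar connection on $B$ plus $-i\alpha\,d\theta$, where $\alpha$ is constant and diagonal with entries in $[0,1)$. These entries are the weights of $A$, and they are the same in all charts along a component of $D$. Since $\cD$ extends over $D$, the number $m=\tr\alpha$ is an integer. We have
\[
\nabla_\tau+i\nabla_\theta=\partial_\tau+i\partial_\theta+\alpha+b,\qquad b\to0 .
\]

Fix $\epsilon>0$ with $2r\epsilon<\delta_0$. We seek a frame $g=(1+u)e^{-\alpha\tau}$ which is holomorphic in $z$. The equation for $u$ is
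\[
Pu=-b(1+u),\qquad P=\partial_\tau+i\partial_\theta+\operatorname{ad}\alpha .
\]
For real $c\notin\Z$ the operator $\partial_\tau+i\partial_\theta+c$ has an integrable fundamental solution on $\R\times S^1$. So $P$ has a right inverse which is bounded in the norm $\sup e^{-\epsilon(\tau-T)}|u|$, uniformly in $T$. Take $T$ large, and cut $b$ off so that it vanishes for $\tau\le T-1$ and is unchanged for $\tau\ge T$. A Neumann series then gives a solution $u$ of small norm. Differentiating the equation shows that $u$ is smooth and that its $w$--derivatives have finite norm.

We check that $g$ is invertible. Let $e_\cD$ be a holomorphic frame of $\cD$ in the chart, and write the exterior product of the columns of $g$ as $z^mfe_\cD$. Then $f$ is holomorphic in $z$, and $|f|$ is comparable to $|\det(1+u)|=O(e^{r\epsilon\tau})$. So $f$ extends over $z=0$. On the circle $\tau=T$, the unitary frame of $\det E$ has connection form close to $-im\,d\theta$, while that of $e_\cD$ is close to zero. So on this circle $f$ is close to a nonzero constant, depending on $w$. By the maximum principle the same is true on the whole disc. Thus $|\det(1+u)|$ is bounded above and below, and $(1+u)^{-1}=O(e^{(r-1)\epsilon\tau})$.

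In the frame $g$ the $\dbar$--operator is $\dbar+\xi\,d\bar w$, where $\xi=g^{-1}\nabla_{\bar w}g$. Integrability implies that $\xi$ is holomorphic in $z$, and $\xi_{jl}=O(e^{(\alpha_j-\alpha_l+r\epsilon)\tau})$. By Lemma \ref{growth}, $\xi$ extends over $z=0$ and preserves the flag there. The extension is smooth by Cauchy's formula. On a smaller disc in the $w$--plane, solve $\partial_{\bar w}q=-\xi q$ by the Neumann series for the Cauchy transform. The solution $q$ is invertible, is holomorphic in $z$, and preserves the flag at $z=0$.

Then $gq$ is a holomorphic frame in which $\hat H^{\pm1}=O(e^{2r\epsilon\tau})$. By Lemma \ref{growth}, the transition matrix between any two such frames extends over $D$ and preserves the flag, as does its inverse. This applies to different charts and to different values of $\epsilon$. We obtain a parabolic bundle $\cE$ which is independent of $\epsilon$, and letting $\epsilon\to0$ shows that the metric is adapted. The determinant is as stated, because $f\det q$ has no zeros.
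\end{proof}

\begin{proposition}\label{necessary}
In any dimension, a parabolic bundle $\cE$ with a Hermitian--Einstein metric $h$ is polystable. It is stable if and only if the Chern connection is irreducible.
\end{proposition}

\begin{proof}
We first prove condition (i). Suppose that some $V_\alpha$ on $D_\lambda$ has a subsheaf of rank $p$ and slope greater than $\mu_\lambda(\cE)$. Let $L$ be its determinant, and let $s_0$ be the resulting nonzero section of $\ext^pV_\alpha\otimes L^{-1}$. There is a metric on $L$ with
\[
K_D=\tfrac pr\Lambda_{\omega_D}(\gamma_\cE|_D)+c
\]
for a constant $c>0$. Using an identification $\cE\cong\varpi^*V$ as in Section \ref{parabolic}, define $f=e^{2p\alpha t}|\varpi^*s_0|_h^2$ on the end.

In a chart, extend $s_0$ to a holomorphic section $s$ of $\ext^p\cE\otimes L^{-1}$ whose coefficients in an adapted frame are independent of $z$. Here $L$ is pulled back by $w$, and we multiply the metric by $e^{2p\alpha\tau}$. Since $\hat H$ is slow, $f-|s|^2$ is negligible. On this bundle $K+c$ is negligible. So (\ref{bochner}) gives
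\[
\Delta f\ge cf-Ce^{-\delta t}.
\]
For small $\epsilon$ and large $t$ we have $\Delta e^{\pm\epsilon t}\le\frac c2e^{\pm\epsilon t}$. Take $C'$ large and any $\eta>0$. Then $\psi=f-C'e^{-\epsilon t}-\eta e^{\epsilon t}$ satisfies $\Delta\psi\ge c\psi$ beyond some fixed $Y_T$, and is negative on $Y_T$ and near infinity. Hence $\psi\le0$, and so $f\le C'e^{-\epsilon t}$. At a point where $s_0\ne0$ this contradicts the fact that $h$ is adapted.

So every subsheaf of every $V_\alpha$ has slope at most $\mu_\lambda(\cE)$. The slope of $V$ is $\mu_\lambda(\cE)$, and (i) follows.

Now apply Proposition \ref{degree}. If $\mu_\lambda(\cF)=\mu_\lambda(\cE)$ for all $\lambda$, it gives $\mu(\cF)\le\mu(\cE)$. Equality implies $\dbar\Pi=0$, in which case $\Pi$ extends over its singular set by Hartogs' theorem and is parallel. Conversely a parallel projection is bounded, so by Lemma \ref{growth} it extends over $D$ and splits $\cE$ as a parabolic bundle. By Proposition \ref{degree} and the inequalities $\mu_\lambda(\cF)\le\mu_\lambda(\cE)$, its image has the same $\mu_\lambda$ and $\mu$ as $\cE$. Decomposing the connection into irreducible summands completes the proof.
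\end{proof}

We may now define $\Psi([A])=[\cE]$, with $\cE$ as in Proposition \ref{extension}.

\begin{proposition}\label{chern}
Let $n=2$. The Chern connection of any Hermitian--Einstein metric $h$ on $\cE$ has finite energy, and the energy is given by (\ref{energy}).
\end{proposition}

\begin{proof}
We first consider the model metric $k$ with the same determinant. On the exact cylinder, the components of the trace-free curvature are multiples of $\dot\Phi$, of $\dbar_D\Phi$ and of its adjoint. So $F_k^0\in L^2$, by Proposition \ref{model} and (\ref{modelchart}).

Take a smooth connection on $\cE\to S$ which equals $\varpi^*\nabla_{k_D}$ near $D$. For this connection $\tr(F^0\wedge F^0)$ vanishes near $D$, and its integral is the right side of (\ref{energy}). This integral differs from $\int_{X_T}\tr(F_k^0\wedge F_k^0)$ by the relative Chern--Simons invariant of the two projectivised connections on $Y_T$. Up to an error whose $k$--norm is exponentially small, as is that of its derivative, we have
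\[
\nabla_k|_{Y_T}=\varpi^*\nabla_{k(T)}+i(\tfrac12\Phi-\alpha)\,\eta,
\]
where $\eta=i(\dbar-\partial)t$ agrees with $d\theta$ up to a negligible form.

Passing from $\varpi^*\nabla_{k_D}$ to $\varpi^*\nabla_{k(T)}$ contributes nothing, since a curve carries no $3$--forms. The second term contributes $o(1)$ plus a multiple of
\[
\int_D\tr\bigl((\tfrac12\Phi-\alpha)F^0_{k(T)}\bigr).
\]
The part involving $\alpha$ is zero, because the $V_\alpha$ are orthogonal and have equal slopes. The part involving $\Phi$ is a multiple of $\int_D\tr(\Phi\dot\Phi)$, which tends to zero. So $\int_X\tr(F_k^0\wedge F_k^0)$ equals the right side of (\ref{energy}).

Next apply (\ref{bochner}) to the identity map $(\cE,k)\to(\cE,h)$. By (\ref{almost}) and Lemma \ref{max}(a), $\tr(k^{-1}h)$ is bounded. The determinants agree, so $h$ and $k$ are mutually bounded. Put $\Upsilon=\nabla_h-\nabla_k$. Then $\Delta\tr(k^{-1}h)\ge c|\Upsilon|^2-Ce^{-\delta t}$, and integrating against $\chi_T$ shows that $\Upsilon\in L^2$.

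Since $\Upsilon$ is a trace-free $(1,0)$--form with $\dbar\Upsilon=F_h-F_k$,
\[
\tr(F_h^0\wedge F_h^0)-\tr(F_k^0\wedge F_k^0)=d\,\tr\bigl(\Upsilon\wedge(F_h^0+F_k^0)\bigr).
\]
Integrating against $\chi_T^2$ gives
\[
\|\chi_TF_h^0\|^2=\int_X\chi_T^2\tr(F_k^0\wedge F_k^0)+O\bigl(T^{-1}(1+\|\chi_TF_h^0\|)\bigr).
\]
So $\|\chi_TF^0_h\|$ is bounded, and letting $T\to\infty$ gives the result.
\end{proof}

\section{Injectivity of $\Psi$}

\begin{proposition}\label{injective}
Two Hermitian--Einstein metrics on $\cE$ with the same determinant have the same Chern connection. The map $\Psi$ is injective.
\end{proposition}

\begin{proof}
Let $g$ be an isomorphism between two parabolic bundles with Hermitian--Einstein metrics, whose determinant metrics have the same curvature. The bundle of homomorphisms has $K=0$, and $\log|g|\le o(t)$ because the metrics are adapted. By Lemma \ref{max}(b), $g$ is parallel. Taking $g$ to be the identity proves the first assertion.

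If the two bundles come from instantons, then the unitary factor in the polar decomposition of $g$ is also parallel. Its determinant is a constant, and dividing by an $r$th root of this constant gives a gauge equivalence.
\end{proof}

\section{From stable bundles to instantons}

We use the following extension of Simpson's theorem \cite{simpson} to manifolds of infinite volume. We state it in the case $\tr K=0$.

\begin{theorem}[Mochizuki {\cite[Theorem 1.2]{mochizuki}}]\label{moc}
Let $X$ be a connected K\"ahler manifold on which bounded subharmonic functions are harmonic. Suppose there is a positive integrable function $\psi$ such that every bounded $f\ge0$ with $\Delta f\ge-b\psi$ satisfies $\sup f\le C(b)(1+\int f\psi)$. Let $k$ be a metric on a holomorphic bundle over $X$, with $\tr K(k)=0$ and $|K(k)|\le C\psi$. Suppose that
\begin{equation}\label{analytic}
\int_X\bigl(\tr(\Pi K(k))-|\dbar\Pi|^2\bigr)<0
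\end{equation}
for every proper nonzero saturated subsheaf, the value $-\infty$ being allowed. Then there is a metric $h$ with $K^0(h)=0$ and $\det h=\det k$, such that $h$ and $k$ are mutually bounded.
\end{theorem}

Our manifold satisfies the hypotheses with $\psi=e^{-\delta t}$, by Lemma \ref{max}(a) and the mean value inequality.

\begin{proposition}\label{existence}
A polystable parabolic bundle $\cE$ has a Hermitian--Einstein metric with any prescribed standard determinant.
\end{proposition}

\begin{proof}
Suppose first that $\cE$ is stable, and let $k$ be the model metric. Poisson's equation is always solvable on a connected noncompact manifold, so we can multiply $k$ by a function to make $\tr K=0$. This changes neither $K^0$ nor the orthogonal projections. By (\ref{almost}) we need only check (\ref{analytic}), with $K^0(k)$ in place of $K(k)$.

Let $\cF$ be a proper nonzero saturated subsheaf over $X$. If $\dbar\Pi\notin L^2$, the integral is $-\infty$. Otherwise $\cF$ extends over $S$ by Proposition \ref{subsheaf}, and the left side in Proposition \ref{degree} has a finite limit. The numbers $\mu_\lambda(\cF)-\mu_\lambda(\cE)$ are nonpositive and the $c_\lambda$ are positive, so all these numbers vanish. The integral is then a positive multiple of $\mu(\cF)-\mu(\cE)$, which is negative by stability. Theorem \ref{moc} applies. Undoing the conformal change gives a metric which is mutually bounded with $k$, and hence adapted.

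Now let $\cE=\bigoplus\cE_j$ be polystable, with summands of rank $r_j$. The form $\gamma_j=\gamma_{\cE_j}/r_j-\gamma_\cE/r$ has degree zero on each $D_\lambda$. So the standard metric on $\det\cE_j$ can be chosen to make $\Lambda_{\omega_D}(\gamma_j|_D)=0$. Then $\Lambda\gamma_j$ is negligible. Its integral is zero by (\ref{classes}), since $\mu(\cE_j)=\mu(\cE)$. By Lemma \ref{max}(c) there is a bounded function $u_j$ with $\Delta u_j=\Lambda\gamma_j$.

Let $h_j$ be a Hermitian--Einstein metric on $\cE_j$ with the determinant just chosen. The metric $h=\bigoplus e^{u_j}h_j$ is adapted, and $K(h)=\frac1r\Lambda\gamma_\cE$. The logarithm of the ratio of $\det h$ to the prescribed metric is bounded and harmonic, hence constant. Multiplying $h$ by a constant finishes the proof.
\end{proof}

Propositions \ref{necessary}, \ref{injective} and \ref{existence} prove Theorem \ref{HE}.

They also show that $\Psi$ is onto. Given $[\cE]\in\cZ$, take a Hermitian--Einstein metric whose determinant is the metric of $\cD$. By Proposition \ref{chern} its Chern connection is an instanton $A$. By the uniqueness in Proposition \ref{extension}, $\Psi([A])=[\cE]$.

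\section{$\Psi$ is a homeomorphism}

Only the last assertion of Theorem \ref{main} remains. We fix the weights and the energy. By first countability it is enough to consider sequences.

\begin{proposition}
The map $\Psi\colon\cM_{\alpha,e}\to\cZ_{\alpha,e}$ is continuous.
\end{proposition}

\begin{proof}
Let $A_\nu\to A$ on compact sets, and let $\cE_\nu$ and $\cE$ be the extensions. The energies are equal, so there is one $T_1$ for which Proposition \ref{decay} applies to $A$ and to all $A_\nu$ with $\nu$ large. In the temporal gauges of a chart it follows that $A_\nu\to A$ uniformly on the whole end, with all derivatives.

The construction of frames in Proposition \ref{extension} requires only that $b$ be small and that the connection form have bounded derivatives. So it applies to all $A_\nu$ with $\nu$ large, using the same $\alpha$, $\epsilon$, $T$ and the same $\tau$--independent gauge change as for $A$. Since $\cE_\nu$ has weights $\alpha$, Lemma \ref{growth} shows that the resulting frames are adapted frames of $\cE_\nu$. The Neumann series depend continuously on their coefficients. So these frames converge, on compact sets disjoint from $D$, to those for $A$. Away from $D$ we may likewise choose convergent local holomorphic frames.

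We obtain a finite cover of $S$ on which the transition matrices of $\cE_\nu$ converge to those of $\cE$. The convergence across $D$ follows from the maximum principle. Use a partition of unity to add up the local maps $\cE\to\cE_\nu$ which take frame to frame. The sum preserves flags, and its matrix in each pair of frames tends to the identity in $C^\infty$. So it is an isomorphism for large $\nu$, and the pulled back $\dbar$--operators converge to that of $\cE$.
\end{proof}

For the inverse we construct nonzero holomorphic maps into an Uhlenbeck limit, as in \cite{d85,owens}. To include the reducible instantons we do this for all exterior powers at once.

\begin{proposition}
The map $\Psi^{-1}\colon\cZ_{\alpha,e}\to\cM_{\alpha,e}$ is continuous.
\end{proposition}

\begin{proof}
Let $\cE_\nu\to\cE$ be polystable structures on a fixed smooth bundle with flags, and let $A_\nu$ and $A$ be the corresponding instantons. It suffices to show that every subsequence of $[A_\nu]$ has a further subsequence converging to $[A]$. We pass to subsequences without comment.

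The isomorphisms of the determinants with $\cD(-\sum m_\lambda D_\lambda)$ converge when normalised at one point. So after scalar automorphisms tending to the identity, we may assume that they are all equal. Construct model metrics $k_\nu$ on $\cE_\nu$, using the same smooth splitting and the same $k_D$. Adapted frames may be chosen to converge. By Lemma \ref{uniform}, the estimate (\ref{almost}) holds uniformly in $\nu$, and $k_\nu$ converges on compact sets to a metric $k_\infty$ which is adapted to $\cE$.

By Uhlenbeck compactness \cite{dk}, after gauge transformations $A_\nu$ converges off a finite set $Z\subset X$ to an instanton $A_\infty$ on a bundle $E_\infty$. Moreover $e(A_\infty)<e$ if $Z$ is nonempty.

Let $g_\nu\colon(\cE_\nu|_X,k_\nu)\to(E,A_\nu)$ be the holomorphic isomorphisms given by the correspondence. For $1\le p\le r$ we have $\Delta\log|\ext^pg_\nu|\ge-Ce^{-\delta t}$, uniformly in $\nu$. By Lemma \ref{max}(a), the number $N_{p,\nu}=\sup_X|\ext^pg_\nu|$ is finite, and is at most a fixed multiple of the supremum over $X_{T_0}$. By the mean value inequality, the $L^2$ norm of $\ext^pg_\nu/N_{p,\nu}$ over $X_{T_0+1}$ is bounded below.

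These maps are bounded by one and satisfy convergent Cauchy--Riemann equations off $Z$. So they converge there to nonzero holomorphic maps
\[
\phi_p\colon\ext^p\cE\to\ext^pE_\infty ,
\]
which extend over $Z$ by Hartogs' theorem. They are bounded with respect to $k_\infty$. With respect to a Hermitian--Einstein metric $h$ on $\cE$ they therefore satisfy $\log|\phi_p|\le o(t)$. By Lemma \ref{max}(b) they are parallel, and in particular nowhere zero.

We now assemble the $\phi_p$ into an isomorphism. At a point of $X-Z$ let $\sigma_1\ge\dots\ge\sigma_r$ be the singular values of $g_\nu$ with respect to $h$. Since $\phi_p$ does not vanish, $\sigma_1\cdots\sigma_p$ is comparable to $N_{p,\nu}$. So $\sigma_p/\sigma_{p+1}$ is comparable to $N_{p,\nu}^2/(N_{p-1,\nu}N_{p+1,\nu})$, where $N_{0,\nu}=1$. We may assume that this ratio tends to infinity for $p=p_1<\dots<p_{l-1}$ and is bounded for all other $p$. These indices do not depend on the point. Put $p_0=0$, $p_l=r$ and $\phi_0=1$.

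At the given point, let $(x_j)$ and $(y_j)$ be limits of the unitary frames in the singular value decompositions. Then $\phi_{p_q}$ is a nonzero multiple of $(x_1^*\wedge\dots\wedge x_{p_q}^*)\otimes(y_1\wedge\dots\wedge y_{p_q})$, and for $q<l$
\[
\phi_{p_q+1}=\phi_{p_q}\wedge\sum_{p_q<j\le p_{q+1}}c_j\,x_j^*\otimes y_j,\qquad c_j\ne0 .
\]
Thus the $\phi_{p_q}$ determine parallel flags in $\cE$ and in $E_\infty$, and the $\phi_{p_q+1}$ determine parallel isomorphisms between the successive quotients. Parallel flags split orthogonally, so we obtain a parallel isomorphism $\cE|_X\to E_\infty$.

As in Proposition \ref{injective}, it follows that $[A_\infty]=[A]$. Hence $e(A_\infty)=e$, the set $Z$ is empty, and $[A_\nu]\to[A]$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}
Suppose that the degree of $\cD$ on each $D_\lambda$ is prime to $r$. Then there is a single weight on each end, and it lies in $\frac1r\Z$. Condition (i) says that $\cE|_D$ is stable, and condition (ii) is empty. For $S=\Sigma\times\CP^1$ and $r=2$, the weights at the two ends lie in $\{0,\frac12\}$, and the involution of \cite{owens} changes both of them. Taking one of the weights to be zero recovers Owens' theorem.
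\end{remark}

\begin{remark}
Theorem \ref{main} applies to $\R\times T^3$ for every flat torus. Choose the orthogonal complex structure which takes $\partial_t$ to the direction of a primitive lattice vector. Then $\R\times T^3$ is the complement of the zero section in a flat unitary line bundle $N$ over an elliptic curve, and we may take $S=\mathbf P(N\oplus\cO)$.
\end{remark}

\begin{remark}
The unbounded factor in the definition of an adapted metric cannot be removed. A Hermitian--Einstein metric is mutually bounded with the model, as in the proof of Proposition \ref{chern}. If $\hat H^{\pm1}$ were bounded, then a sequence of translates of $k(\tau)$ would converge to a constant solution of (\ref{newton}), and $V$ would be polystable.
\end{remark}

\end{document}
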